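# SURFACE SUBGROUPS OF KLEINIAN GROUPS CONTAINING A GIVEN SUBGROUP

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper, *surface subgroups* are fundamental groups of closed orientable surfaces of genus at least two, and *Kleinian groups* are discrete subgroups of ${\rm PSL}(2,\mathbb C)$, possibly with torsion. Lackenby [21] proved that an infinite, finitely generated Kleinian group with a finite non-cyclic subgroup is virtually free, unless it contains $\mathbb Z\times\mathbb Z$ or a surface subgroup. Only the co-compact case is difficult, and there Kahn and Markovic [18] removed the hypothesis on torsion. Neither theorem says which elements the surface subgroup contains. We show that these can be prescribed.

**Theorem 1.1.** *Let $\Gamma$ be a co-compact Kleinian group. Then every finitely generated free subgroup $F$ of $\Gamma$ is contained in a surface subgroup of $\Gamma$. This surface subgroup may be chosen to be quasi-Fuchsian. It may also be chosen to be a virtual fibre.*

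A *virtual fibre* is the fundamental group of the fibre in a finite manifold cover of $\Gamma\backslash\mathbb H^3$ that fibres over the circle. We do not pass to a finite index subgroup of $F$. For example, every loop in a closed hyperbolic 3-manifold has a closed lift, in some fibred finite cover, that is homotopic into the fibre. The hypothesis on $F$ is necessary, because infinite index subgroups of surface groups are free.

A finitely generated, torsion-free subgroup of $\Gamma$ that is not free contains a surface subgroup. This follows from [18] if its index is finite, and from the compact core argument in [21, Section 1] otherwise. So we have the following consequence.

**Corollary 1.2.** *Every finitely generated, torsion-free subgroup of a co-compact Kleinian group either contains a surface subgroup or is contained in one.*

For quasi-Fuchsian subgroups, we can allow $F$ to have torsion, and $\Gamma$ to have cusps or infinite co-volume. We call a Kleinian group *quasi-Fuchsian* if it is convex co-compact, its limit set is a Jordan curve, and it preserves each side of this curve. Such a group is the fundamental group of a closed orientable hyperbolic 2-orbifold.

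**Theorem 1.3.** *Let $\Gamma$ be a Kleinian group that has finite co-volume or is convex co-compact. A convex co-compact subgroup $F$ lies in a quasi-Fuchsian subgroup of $\Gamma$ if and only if $F$ preserves a Jordan domain whose boundary lies in the limit set of $\Gamma$.*

The finite non-cyclic subgroups in Lackenby's theorem preserve no Jordan domain. However, each of them contains a dihedral group (we count $\mathbb Z/2\times\mathbb Z/2$ as dihedral), and the surface subgroup can be made invariant under this.

**Theorem 1.4.** *A finite subgroup of a co-compact Kleinian group normalises a surface subgroup if and only if it is cyclic or dihedral.*

We now compare these results with earlier work. The surfaces of Kahn and Markovic have limit sets close to any given round circle. Cooper and Futer [12] and Kahn and Wright [19] extended this to finite co-volume. Liu and Markovic [23] constructed surfaces with prescribed homology class or boundary, up to multiples. Lafont, Rao and Sun [22] studied surface subgroups with prescribed finite quotients. Agol [3, 4], using the work of Wise [29], proved that virtual fibres exist. When $F$ is trivial, Theorem 1.1 reduces to the theorems of Kahn–Markovic and Agol, both of which we use. To our knowledge, the relative statements are new. We do not treat subgroups $F$ with parabolic elements, or fibrations of cusped manifolds.

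The proof of Theorem 1.3 runs as follows. Outside the given Jordan domain, we choose finitely many quasi-Fuchsian limit sets whose $F$-translates have connected union. We combine their stabilisers with $F$, keeping control of the limit set, and take a boundary subgroup of the result. The combination argument is due to Gitik [14] and Baker and Cooper [6], and closed surfaces were obtained from such combinations in [6], [12] and [25]. It requires passing to finite index subgroups, and we recover the whole of $F$ by intersecting conjugates. This occupies Sections 3 and 4. Theorem 1.4 is deduced in Section 5.

Fibres need a further idea, because $F$ need not lift to the covers produced by Agol's fibring criterion. In Section 6, we use theorems of Kielak [20] and Herrmann [17] to prove a version of the criterion in which the cover is pulled back from a quotient group. In Section 7, we construct a norm-minimising surface that cuts every non-trivial element of $F$, but has zero algebraic intersection with each. Group-theoretic Dehn filling along some of its components then gives a suitable quotient in which $F$ dies.

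## 2. Preliminaries on Kleinian groups

Fix a basepoint $o\in\mathbb H^3$, and write $|g|=d(o,go)$. A Kleinian group $G$ is *convex co-compact* if the orbit $Go$ is quasi-convex. This includes finite groups and loxodromic cyclic groups. Let $\Lambda(G)\subset S^2$ be its limit set and let $\Omega(G)=S^2-\Lambda(G)$. We call the components of $\Omega(G)$ the *holes* of $G$.

We use the following standard facts about convex co-compact groups $G$, $Q$ and $R$ (see [24], [28] and [1]).

1. $G$ acts properly discontinuously and co-compactly on $\Omega(G)$. Every $G$-invariant Jordan curve contains $\Lambda(G)$.
2. If $Q$ and $R$ lie in a common Kleinian group, then a point at bounded distance from both $Qo$ and $Ro$ is at bounded distance from $(Q\cap R)o$. The group $Q\cap R$ is convex co-compact, with limit set $\Lambda(Q)\cap\Lambda(R)$.
3. If a component $Z$ of $\Lambda(G)$ is not a point, then its stabiliser is convex co-compact, with limit set $Z$.
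4. If $\Lambda(G)$ is non-empty and connected, then the stabiliser of each hole is quasi-Fuchsian, and its limit set is the boundary of the hole.

By a *$\Gamma$-circle*, we mean the limit set of a quasi-Fuchsian subgroup of $\Gamma$.

**Theorem 2.1** ([18], [12], [19]). *If $\Gamma$ has finite co-volume, then any two disjoint round circles in $S^2$ are separated by a $\Gamma$-circle.*

**Theorem 2.2** ([4], [29], [15]). *In a finitely generated Kleinian group, every finitely generated subgroup is separable, that is, an intersection of finite index subgroups. A co-compact Kleinian group has a finite index normal subgroup $\Gamma'$ that is the fundamental group of a compact special cube complex. Each convex co-compact subgroup of $\Gamma'$ is a retract of a finite index subgroup of $\Gamma'$.*

**Theorem 2.3** ([2], [10], [11]). *A finitely generated subgroup of a co-compact Kleinian group either is convex co-compact or contains a virtual fibre with finite index.*

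**Lemma 2.4.** *Let $\Gamma$ be a convex co-compact Kleinian group. Then any finitely generated free subgroup $F$ lies in a torsion-free, finite index subgroup of $\Gamma$.*

*Proof.* All finite index subgroups of $F$ are separable in $\Gamma$. So the closure of $F$ in the profinite completion $\hat\Gamma$ is the free profinite group $\hat F$, which is torsion-free. The non-trivial torsion elements of $\Gamma$ lie in finitely many conjugacy classes. Their $\hat\Gamma$-conjugates therefore form a compact set that misses $\hat F$. Since $\hat F$ is an intersection of open subgroups, some open subgroup containing $F$ misses this set. Intersect it with $\Gamma$. $\square$

## 3. Combining subgroups

In this section, all groups are subgroups of one finitely generated Kleinian group.

**Lemma 3.1.** *Let $Q$ and $R$ be convex co-compact.*

*(a) There is a finite index subgroup $Q'$ of $Q$ with the following property. For each compact set $Y\subset S^2$ that misses $\Lambda(Q)\cup Q\Lambda(R)$, there is a finite index subgroup $R'$ of $R$ such that $\langle Q',R'\rangle$ is convex co-compact and its limit set misses $Y$.*

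*(b) For each compact set $Y\subset S^2$ that misses $\Lambda(Q)\cup\Lambda(R)$, there are finite index subgroups $Q'\le Q$ and $R'\le R$ such that $\langle Q',R'\rangle$ is convex co-compact and its limit set misses $Y$.*

*Proof.* Let $C=Q\cap R$. By separability, there are finite index subgroups $Q_n\le Q$ and $R_n\le R$, containing $C$, all of whose elements $g\notin C$ satisfy $|g|\ge n$. Put $G_{m,n}=\langle Q_m,R_n\rangle$.

Any $g\in G_{m,n}-C$ is a product $g_1\cdots g_l$ of elements lying alternately in $Q_m-C$ and $R_n-C$. Choose such a product with $\sum|g_i|$ minimal. Let $t$ be the Gromov product of $g_i^{-1}o$ and $g_{i+1}o$ at $o$. The points at distance $t$ from $o$ on $[o,g_i^{-1}o]$ and $[o,g_{i+1}o]$ are uniformly close to each other. One is close to $Qo$ and the other to $Ro$. By Fact 2, both lie within $K$ of $co$ for some $c\in C$, where $K$ depends only on $Q$ and $R$. Hence
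$$|g_ic|+|c^{-1}g_{i+1}|\le |g_i|+|g_{i+1}|-2t+2K,$$
and minimality gives $t\le K$.

The broken geodesic with vertices $o,\ g_1o,\ g_1g_2o,\dots,\ go$ thus has bounded Gromov products at its corners. By the local-to-global principle, there are constants $L$ and $k$ such that, when $m,n\ge L$, it lies within Hausdorff distance $k$ of $[o,go]$. Since $Q_m$ and $R_n$ have quasi-convex orbits, so does $G_{m,n}$.

For (b), take $m=n$. The first segment of the broken geodesic has length at least $n$, and lies uniformly close to $Qo\cup Ro$. For $g\in C$, the whole of $[o,go]$ lies close to $Qo$. Passing to limits, we see that for each $\xi\in\Lambda(G_{n,n})$, the point at distance $n/2$ along $[o,\xi)$ is uniformly close to $Qo\cup Ro$. So, as $n\to\infty$, the sets $\Lambda(G_{n,n})$ accumulate only on $\Lambda(Q)\cup\Lambda(R)$. This proves (b).

For (a), take $Q'=Q_L$. If $g\in G_{L,n}-Q_L$, then its product begins with $r$ or $qr$, where $q\in Q_L$ and $r\in R_n-C$. The corresponding part of the broken geodesic lies uniformly close to $QRo$, and reaches distance $n/2$ from $o$. As before, the sets $\Lambda(G_{L,n})$ accumulate only on limit points of $QRo$.

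It remains to locate these. Suppose that $q_jr_jo\to\xi$. If some coset $q_jR$ occurs infinitely often, then $\xi\in Q\Lambda(R)$. Otherwise, the uniformly quasi-convex sets $q_jRo$ leave every compact set, so their visual diameters tend to zero. Then $q_jo\to\xi$, and $\xi\in\Lambda(Q)$. $\square$

**Proposition 3.2.** *Let $F,R_1,\dots,R_k$ be convex co-compact. Let $Y\subset S^2$ be a compact set that misses $\Lambda(F)$ and each $F\Lambda(R_i)$. Then there is a convex co-compact group $\Delta\ge F$ whose limit set contains each $\Lambda(R_i)$ and misses $FY$.*

*Proof.* We may assume that $k\ge1$. Let $F_i\le F$ be the subgroup given by Lemma 3.1(a) for $F$ and $R_i$. Write $F=F_iA_i$ with $A_i$ finite, and apply that lemma to the compact set $A_iY$. We obtain a convex co-compact group $G_i\ge F_i$ whose limit set contains $\Lambda(R_i)$ and misses $F_iA_iY=FY$.

Each $G_i$ has only finitely many $F$-conjugates, and their limit sets all miss $Y$. Repeated use of Lemma 3.1(b) gives a convex co-compact group $G$ that contains a finite index subgroup of each of these conjugates, and whose limit set misses $Y$. Thus $G\cap F$ has finite index in $F$, and $\Lambda(G)$ contains each $F\Lambda(R_i)$.

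Let $G^*=\bigcap_{f\in F}fGf^{-1}$. This is a finite intersection. By Fact 2, it is convex co-compact, with limit set $\bigcap_f f\Lambda(G)$. This set contains each $\Lambda(R_i)$ and misses $FY$. Now $F$ normalises $G^*$, and $G^*\cap F$ has finite index in $F$. So $\Delta=G^*F$ is a group containing $G^*$ with finite index, and it is as required. $\square$

## 4. The quasi-Fuchsian case

In the first four results of this section, $\Gamma$ has finite co-volume. If two round circles cross, then so do the $\Gamma$-circles that Theorem 2.1 provides in thin annuli about them. We may therefore replace any finite chain of crossing round circles by a nearby chain of intersecting $\Gamma$-circles.

**Lemma 4.1.** *Let $U\subset S^2$ be non-empty, open and connected, and let $f_1,\dots,f_k$ be homeomorphisms of $S^2$ preserving $U$. Then there is a non-empty, connected, finite union $W\subset U$ of $\Gamma$-circles that meets each $f_iW$.*

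*Proof.* Pick a $\Gamma$-circle $J\subset U$. By following paths in $U$ with chains of small circles, we find a connected finite union of $\Gamma$-circles in $U$ that has points on both sides of $J$ and of each $f_iJ$. It meets all these curves. Add $J$ to it. $\square$

If the $f_i$ generate a group $F$, then $FW$ is connected.

**Proposition 4.2.** *Let $F\le\Gamma$ be convex co-compact, and let $U\subset\Omega(F)$ be open and $F$-invariant. Let $W\subset U$ be a non-empty finite union of $\Gamma$-circles such that $FW$ is connected. Then $\Gamma$ has a convex co-compact subgroup $\Delta\ge F$ with connected limit set, such that $W\subset\Lambda(\Delta)\subset U\cup\Lambda(F)$.*

*Proof.* By Fact 1, $\Omega(F)-U=FY$ for some compact $Y$. Apply Proposition 3.2 to $F$, the groups giving the circles of $W$, and $Y$. In the resulting limit set, the component containing $FW$ is $F$-invariant. Let $\Delta$ be its stabiliser, and use Fact 3. $\square$

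**Corollary 4.3.** *If a convex co-compact group $F\le\Gamma$ preserves a Jordan domain $U$, then it lies in a quasi-Fuchsian subgroup $S\le\Gamma$ with $\Lambda(S)\subset U\cup\Lambda(F)$.*

*Proof.* By Fact 1, $\Lambda(F)\subset\partial U$. Take $\Delta$ from Lemma 4.1 and Proposition 4.2. The hole of $\Delta$ containing $S^2-\overline U$ is $F$-invariant. Let $S$ be its stabiliser, and use Fact 4. $\square$

**Corollary 4.4.** *Every open annulus $U\subset S^2$ contains a $\Gamma$-circle that separates its ends.*

*Proof.* Let $W\subset U$ be a closed chain of small $\Gamma$-circles following a core curve. It contains an essential loop of $U$. Apply Proposition 4.2 with $F$ trivial. The two components of $S^2-U$ lie in different holes of $\Delta$. Take the boundary of one of these holes. $\square$

*Proof of Theorem 1.3.* The condition is clearly necessary. When $\Gamma$ has finite co-volume, it is sufficient by Corollary 4.3. So suppose that $\Gamma$ is convex co-compact, with infinite co-volume, and that $F$ preserves a Jordan domain $D$ with $\partial D\subset\Lambda(\Gamma)$. Put $U=S^2-\overline D$. By Fact 3, we may replace $\Gamma$ by the stabiliser of the component of $\Lambda(\Gamma)$ containing $\partial D$. Thus $\Lambda(\Gamma)$ is connected.

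Let $\Gamma_0\le\Gamma$ be torsion-free of finite index, and let $F_0=F\cap\Gamma_0$. Brooks [9] proved that a torsion-free convex co-compact Kleinian group is quasi-conformally conjugate to a subgroup of a co-compact one. Let $\Gamma^+$ be such a co-compact group for $\Gamma_0$, and identify the two spheres by the conjugacy. This identification preserves limit sets and convex co-compactness of subgroups of $\Gamma_0$.

Apply Lemma 4.1 in $\Gamma^+$, using generators of both $F$ and $F_0$, and then apply Proposition 4.2 to $F_0$. We obtain a convex co-compact group $\Delta^+$, with $F_0\le\Delta^+\le\Gamma^+$, whose limit set $X$ lies in $\overline U$ and is such that $FX$ is connected. Put $H=\Delta^+\cap\Gamma_0$. By Fact 2, $\Lambda(H)=X\cap\Lambda(\Gamma)$.

The set $X-\Lambda(\Gamma)=X\cap\Omega(H)$ has compact quotient by $H$. So the holes of $\Gamma$ that meet $X$ form finitely many $H$-orbits. They all lie in $U$, because they miss $\partial D$. By Fact 4, their boundaries are $\Gamma$-circles.

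Choose a non-empty compact set $Y\subset D$ such that $FY$ is connected. After adding finitely many translates, we may assume that $F_0Y=FY$. Apply Proposition 3.2 to $H$, the stabilisers of representatives of these holes, and $Y$. This gives a subgroup of $\Gamma$ whose limit set misses $HY\supset FY$. Apply Proposition 3.2 again, to $F$ and this subgroup. We obtain a convex co-compact group $\Delta$, with $F\le\Delta\le\Gamma$, whose limit set misses $FY$ and contains
$$Z=(FX\cap\Lambda(\Gamma))\cup\bigcup_B\partial B,$$
where $B$ ranges over the holes of $\Gamma$ that meet $FX$. The set $Z$ is infinite and $F$-invariant.

We claim that $Z$ lies in one component of $\Lambda(\Delta)$. If not, some Jordan curve in $\Omega(\Delta)$ separates two points of $Z$. This curve meets the connected set $FX\cup\bigcup_B\overline B$ but misses $Z$. So it meets some $B$ and misses $\partial B$, and hence lies in $B$. But then it cannot separate the connected set $\Lambda(\Gamma)$, which contains $Z$. This proves the claim.

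The stabiliser of this component contains $F$ and has connected limit set. Its hole containing $FY$ is $F$-invariant, and Fact 4 completes the proof. $\square$

We can now prove the quasi-Fuchsian part of Theorem 1.1. By Lemma 2.4, we may assume that $\Gamma$ is torsion-free. By Theorem 2.3, $F$ is convex co-compact, and so it is a Schottky group. Every Schottky group is quasi-conformally conjugate to a Fuchsian one, and hence preserves a Jordan domain. Now apply Corollary 4.3.

## 5. The dihedral case

In this section, we prove Theorem 1.4. Suppose first that a finite group $F$ normalises a surface subgroup $S$. The non-elementary Kleinian group $SF$ has no non-trivial finite normal subgroup. So it acts faithfully on its Gromov boundary, which is a circle. Hence $F$ is cyclic or dihedral.

Conversely, it suffices to place $F$ in a subgroup of $\Gamma$ that is the fundamental group of a closed hyperbolic 2-orbifold, since such a group has a normal surface subgroup. For cyclic $F$, Corollary 4.3 does this. So assume that $F$ is generated by $z\mapsto e^{2\pi i/n}z$ and $z\mapsto1/z$, where $n\ge2$.

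*Claim.* There is a convex co-compact group $F'$, with $F\le F'\le\Gamma$, that is the fundamental group of a compact 2-orbifold $P$ whose non-mirror boundary is a single circle. Moreover, the element $\beta$ given by this circle preserves a Jordan domain $U\subset\Omega(F')$ such that $fU\cap U=\emptyset$ for all $f\in F'-\langle\beta\rangle$.

The group $F$ acts as a reflection group on the plane $\Pi$ bounded by the unit circle. A fundamental sector has ideal vertices $p_1=1$ and $p_2=e^{\pi i/n}$. Let $\tau_j\in F$ be the involution fixing $\pm p_j$. There are rotations $u_j\in F$ and points $q_j$ with $u_jq_j=-p_j$ and $\{q_1,q_2\}=\{p_1,p_2\}$. Since $\Gamma$ is co-compact, it contains a loxodromic element $\gamma_j$ with repelling point $-p_j$ and attracting point $p_j$. Put $h_j=\gamma_j^Nu_j$, where $N$ is large.

Let $H_j$ be a small half-space about $p_j$, whose boundary is perpendicular to the axis of $\tau_j$. Then the complement $H_j^*$ of $h_j^{-1}H_j$ is a small half-space about $q_j$. Remove the images of $H_1$ and $H_2$ from one copy of $F\backslash\mathbb H^3$, and the images of $H_1^*$ and $H_2^*$ from another. Glue the two pieces along their totally geodesic boundaries, using $h_1$ and $h_2$. The result is a complete convex co-compact orbifold $F'\backslash\mathbb H^3$, with $F\le F'\le\Gamma$.

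Now replace each $\gamma_j$ by the pure translation with the same axis and length. This changes the gluing maps by an isotopy, so it does not change the topological type of the orbifold together with its conformal boundary. The new group preserves $\Pi$. The quotient of $\Pi$ consists of two truncated sectors, glued to form an annulus. One side of this annulus is a mirror with two corners, and the other is a circle at infinity. This gives $P$. The circle at infinity is embedded in the conformal boundary and misses its cone points. Transfer it to $F'\backslash\Omega(F')$, and let $U$ be the $\beta$-invariant component of the inverse image of a thin annulus about it. This proves the claim.

By Corollary 4.3 and Lemma 2.4, $\beta$ lies in a torsion-free quasi-Fuchsian group $S\le\Gamma$ with $\Lambda(S)\subset U\cup\Lambda(\langle\beta\rangle)$. The set $V=\Omega(\langle\beta\rangle)-U$ lies in $\Omega(S)$, and $V=\langle\beta\rangle V_0$ for some compact $V_0$. Only finitely many $s\in S$ satisfy $sV_0\cap V_0\ne\emptyset$. So, after passing to a finite index subgroup of $S$ containing $\beta$, we have $sV\subset U$ for all $s\in S-\langle\beta\rangle$. By Scott's theorem [27], we may also assume that $\beta$ is a simple closed curve on the surface of $S$. Since $fU\subset V$ for all $f\in F'-\langle\beta\rangle$, the ping-pong lemma gives
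$$\langle F',S\rangle=F'*_{\langle\beta\rangle}S.$$

Cut the surface along $\beta$, take a component, and attach a copy of $P$ to each of its boundary circles. This gives a closed hyperbolic 2-orbifold, whose fundamental group $A$ contains $F'$. If $\beta$ separates, then $A$ is a sub-amalgam of $F'*_{\langle\beta\rangle}S$. If it does not, then $F'*_{\langle\beta\rangle}S$ is the HNN extension of $A$ that identifies the two copies of $F'$. In both cases $F\le A\le\Gamma$, which proves Theorem 1.4. $\square$

## 6. A criterion for fibring

We use Agol's class of RFRS groups [3]. Apart from Theorem 6.3 below, we need only the fact that a group that virtually embeds in a right-angled Artin group is virtually RFRS. This applies to subgroups of finite products of virtually compact special groups [15].

**Theorem 6.1.** *Let $M$ be a closed orientable hyperbolic 3-manifold. Let $\Sigma\subset M$ be a non-empty, closed, oriented, incompressible surface without spheres that minimises the Thurston norm, and let $\phi\colon\pi_1(M)\to\mathbb Z$ be its dual class. Let $\rho$ be a homomorphism from $\pi_1(M)$ onto a RFRS group $Q$. Suppose that $\rho$ is injective on the fundamental group of each component of $M-\Sigma$. Then $\ker\rho\cap\ker\phi$ lies in a virtual fibre.*

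For a homomorphism $\psi\colon G\to\mathbb Z$, the *Novikov ring* ${\rm Nov}(G,\psi)$ consists of the formal sums $\sum a_gg$, with $a_g\in\mathbb Q$, that have only finitely many non-zero terms below each value of $\psi$. We need three known results.

**Theorem 6.2** (Herrmann [17]). *Let $M$ and $\Sigma$ be as above, and let $W$ be a component of $M$ cut along $\Sigma$. Let $\partial_+W$ be the part of $\partial W$ where the transverse orientation of $\Sigma$ points outwards. Then all $\ell^2$-Betti numbers of $(W,\partial_+W)$ vanish.*

**Theorem 6.3** (Kielak [20, Theorem 5.2]). *Let $Q$ be a finitely generated RFRS group. Let $D$ be a finite chain complex of finitely generated free $\mathbb QQ$-modules, with vanishing $\ell^2$-Betti numbers. Then there are a finite index subgroup $Q'$ and a homomorphism $\psi\colon Q'\to\mathbb Z$ such that ${\rm Nov}(Q',\psi)\otimes_{\mathbb QQ'}D$ is acyclic.*

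**Theorem 6.4** (Sikorav, see [20, Section 3]; Bieri–Neumann–Strebel [7, Theorem E]). *Let $M$ be a closed orientable hyperbolic 3-manifold, and let $\chi\colon\pi_1(M)\to\mathbb Z$ be non-zero. If $H_1(M;{\rm Nov}(\pi_1(M),\chi))=0$, then $\ker\chi$ is the fibre group of a fibration of $M$ over the circle.*

*Proof of Theorem 6.1.* Write $\Gamma=\pi_1(M)$. Triangulate $M$ with $\Sigma$ as a subcomplex, and let $(C,\partial)$ be the rational simplicial chain complex of the universal cover. The inverse image $\tilde\Sigma$ of $\Sigma$ cuts this cover into *chambers*. Give each chamber an integer *height*, so that the height rises by one when $\tilde\Sigma$ is crossed positively. An element $g\in\Gamma$ changes heights by $\phi(g)$.

Assign each simplex in $\tilde\Sigma$ to the higher of its two adjacent chambers. Assign each other simplex to the chamber that contains it. Then $\partial=\partial_0+\partial_1$, where $\partial_0$ preserves the assigned chamber and $\partial_1$ raises its height by one. The complex $(C,\partial_0)$ is the direct sum of the relative complexes $C_*(\tilde W,\partial_+\tilde W)$, over all chambers $\tilde W$.

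Let $D=\mathbb QQ\otimes_{\mathbb Q\Gamma}(C,\partial_0)$. Induction along an injective homomorphism preserves $\ell^2$-Betti numbers. So those of $D$ vanish, by Theorem 6.2. Take $Q'$ and $\psi$ from Theorem 6.3, and put $\Gamma'=\rho^{-1}(Q')$. As a complex of $\mathbb QQ'$-modules,
$$D=\bigoplus_u\ \mathbb QQ'\otimes_{\mathbb QH_u}C_*(\tilde W_u,\partial_+\tilde W_u),$$
where the $\tilde W_u$ represent the $\Gamma'$-orbits of chambers, and $H_u\le\Gamma'$ are their stabilisers. Choose bases consisting of simplices assigned to the $\tilde W_u$.

Each summand becomes acyclic over ${\rm Nov}(Q',\psi)$, and hence has a chain contraction. Discard all terms of this contraction on which $\psi$ is sufficiently large. This leaves matrices $s$ over $\mathbb QQ'$ such that
$$\partial_0s+s\partial_0=1-A,\tag{$*$}$$
where $\psi$ is positive on every group element occurring in $A$.

On the $u$th summand, the entries of $\partial_0$ lie in $\mathbb Q[\rho(H_u)]$. The map $\mathbb QQ'\to\mathbb Q[\rho(H_u)]$ that deletes the terms outside $\rho(H_u)$ is a map of $\mathbb Q[\rho(H_u)]$-bimodules. Applying it to $(*)$, we may assume that $s$ and $A$ also have their entries in $\mathbb Q[\rho(H_u)]$. Since $\rho$ is injective on $H_u$, we can lift them to $\mathbb QH_u$. Thus $(*)$ holds on $C$ itself, for $\mathbb Q\Gamma'$-linear maps $s$ and $A$ that preserve the assigned chambers. Therefore
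$$\partial s+s\partial=1-A+B,$$
where $B=\partial_1s+s\partial_1$ raises height by one.

Let $\chi=N\phi+\psi\rho\colon\Gamma'\to\mathbb Z$, where $N$ is a large integer. This is non-zero, because $\phi$ is. For a basis simplex $\sigma$ and $g\in\Gamma'$, define the *weight* of $g\sigma$ to be $N$ times its height, plus $\psi\rho(g)$. This is the weight of $\sigma$ plus $\chi(g)$. The map $A$ raises weights by at least one. So does $B$ when $N$ is large, since only finitely many group elements occur in its matrices.

Hence the series $\sum_{k\ge0}(A-B)^k$ converges on ${\rm Nov}(\Gamma',\chi)\otimes_{\mathbb Q\Gamma'}C$, and inverts $1-A+B$. This complex therefore has a null-homotopic automorphism, and so it is acyclic. By Theorem 6.4, $\ker\chi$ is a virtual fibre. It contains $\ker\rho\cap\ker\phi$. $\square$

## 7. The fibred case

We now complete the proof of Theorem 1.1. A family $\{P_i\}$ of subgroups is *malnormal* if $P_i\cap gP_jg^{-1}$ is trivial unless $i=j$ and $g\in P_i$. We need the following form of Dehn filling.

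**Theorem 7.1** (Wise, Osin). *Let $\Gamma$ be a torsion-free co-compact Kleinian group. Let $P_1,\dots,P_r$ be a malnormal family of convex co-compact subgroups. Let $H_1,\dots,H_l$ be convex co-compact subgroups, such that $\{P_1,\dots,P_r,H_j\}$ is malnormal for each $j$. Then there are finite index normal subgroups $N_i\lhd P_i$ such that $\Gamma/\langle\!\langle N_1,\dots,N_r\rangle\!\rangle$ is virtually compact special and each $H_j$ injects into it.*

Indeed, the malnormal special quotient theorem ([29], [5]) gives the first conclusion whenever the $N_i$ lie in certain fixed finite index subgroups of the $P_i$. Also, $\Gamma$ is hyperbolic relative to $\{P_1,\dots,P_r,H_j\}$ by [8, Theorem 7.11]. So [26, Theorem 1.1], with trivial filling kernel in $H_j$, gives the second conclusion whenever the $N_i$ avoid a certain finite set of non-trivial elements. Residual finiteness lets us satisfy all these requirements.

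Let $\Gamma$ and $F$ be as in Theorem 1.1. By Lemma 2.4, we may assume that $\Gamma$ is torsion-free. We may also assume that $F$ has rank $r\ge1$. Throughout, we are free to replace $\Gamma$ by a finite index subgroup containing $F$.

*Claim 1.* After such a replacement, $M=\Gamma\backslash\mathbb H^3$ contains an embedded, oriented, norm-minimising surface $\Sigma$ with quasi-Fuchsian components, with the following properties. Here $T$ is the tree dual to its inverse image in $\mathbb H^3$.

(i) The class $\phi$ dual to $\Sigma$ vanishes on $F$.

(ii) The stabilisers of distinct edges of $T$ intersect trivially.

(iii) $F$ acts freely on a subtree $T_F$. The quotient $F\backslash T_F$ is a rose with $r$ petals, each made of four edges, and it embeds in $\Gamma\backslash T$.

(iv) The graph $\Gamma\backslash T$ is bipartite.

*Proof.* Since $F$ is a Schottky group, it has a basis $f_1,\dots,f_r$ and disjoint closed Jordan discs $B_1,B_1',\dots,B_r,B_r'$ such that $f_j$ maps $S^2-B_j$ onto the interior of $B'_j$. Outside these discs, choose disjoint open annuli $U_1,\dots,U_{4r}$, four parallel to each $\partial B_j$. Their $F$-translates are pairwise disjoint and miss $\Lambda(F)$.

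By Corollary 4.4, each $U_i$ contains an essential curve $J_i=\Lambda(S_i)$, where $S_i\le\Gamma$ is quasi-Fuchsian. All but finitely many elements of $S_i$ map $S^2-U_i$ into some disc in $U_i$. Passing to a finite index subgroup of $S_i$, we may assume that all its non-trivial elements do so.

Let $G=\langle F,S_1,\dots,S_{4r}\rangle$. Associate the annulus $fU_i$ with the group $fS_if^{-1}$, for each $f\in F$. Consider a non-empty reduced word in these groups. It maps everything outside the annulus of its last letter into a disc in the annulus of its first letter. In particular, it does not preserve $\Lambda(F)$. It follows that
$$G=F*S_1*\dots*S_{4r}.$$
It also follows that each $G$-translate of a curve $J_i$ either is an $F$-translate, or lies in a disc in $\Omega(F)$ and so does not separate $\Lambda(F)$.

By Theorem 2.3, $G$ is convex co-compact. Let $X$ be its convex core, and cut $X$ along compression discs until the boundary is incompressible. By uniqueness of free product decompositions, the pieces other than balls have fundamental groups conjugate to the $S_i$, one for each $i$. These pieces are products of a surface and an interval [16, Theorem 10.6]. So $X$ contains disjoint embedded surfaces $\Sigma_i$ carrying the groups $S_i$. Let $\Sigma$ be their union. For each $j$, orient the four corresponding surfaces so that two of their curves are transversely oriented towards $B_j$ and two away from it.

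We next choose the cover. By separability, $X$ embeds in the finite cover given by some subgroup $\Gamma_1\ge G$. Let $\Gamma'$ be as in Theorem 2.2, and put $G_0=G\cap\Gamma'$. Some finite index subgroup of $\Gamma'\cap\Gamma_1$ retracts onto $G_0$. Let $K$ be the intersection of its $G$-conjugates. Then $K$ has finite index, retracts onto $G_0$, is normalised by $G$, and satisfies $K\cap G=G_0$. Replace $\Gamma$ by $KG$. Now $X$ is embedded in $M$, and its inverse image in $K\backslash\mathbb H^3$ is connected, with fundamental group $G_0$.

To see that $\Sigma$ is norm-minimising, let $\Sigma_K$ be its inverse image in $K\backslash\mathbb H^3$. By Kurosh's theorem, $G_0$ is the free product of a free group and the groups of the components of $\Sigma_K$. So there is a homomorphism $K\to G_0\to{\rm PSL}(2,\mathbb R)$ that is Fuchsian, with positive Euler number, on each oriented component. Its Euler class takes the value $|\chi(\Sigma_K)|$ on $[\Sigma_K]$. By the Milnor–Wood inequality, $\Sigma_K$ is norm-minimising, and therefore so is $\Sigma$.

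Since $X$ is embedded, the convex hull of $\Lambda(G)$ is disjoint from its translates under $\Gamma-G$. So $G$ is malnormal in $\Gamma$. The free factors $S_i$ form a malnormal family in $G$, and (ii) follows.

A lift of $\Sigma$ that lies in another translate of this hull misses every geodesic with endpoints in $\Lambda(F)$. So its limit curve does not separate $\Lambda(F)$. Thus the edges of $T$ whose curves separate $\Lambda(F)$ are exactly those given by the $F$-translates of the $J_i$. Any edge lying between two such edges also separates $\Lambda(F)$, so they form a subtree $T_F$. This is the tree dual to the curves $fJ_i$, which is the Cayley tree of $F$ with each edge divided into four. Our choice of orientations gives $\phi(f_j)=0$, which is (i).

The rose $F\backslash T_F$ maps to $\Gamma\backslash T$ injectively on edges, so this map is an immersion. By Marshall Hall's theorem, it lifts to an embedding in a finite cover of $\Gamma\backslash T$. The rose is bipartite, so after a further double cover, if necessary, we may assume that this graph is bipartite. Replace $M$ by the corresponding cover, and $\Sigma$ by its inverse image, which is still norm-minimising [13, Corollary 6.13]. This gives (iii) and (iv), and preserves (i) and (ii). $\square$

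Let $E$ consist of one edge from each petal of the rose. Call a vertex of $T$ *remote from $E$* if its image in $\Gamma\backslash T$ is not an endpoint of an edge in $E$.

*Claim 2.* There are a finite index subgroup $\Gamma_E\le\Gamma$ containing $F$, and a homomorphism $\rho_E$ from $\Gamma_E$ to a virtually compact special group, such that $\rho_E$ kills $F$ and is injective on the $\Gamma_E$-stabiliser of each vertex remote from $E$.

*Proof.* Let $P_1,\dots,P_r$ be the stabilisers of lifts of the edges in $E$. Let $H_1,\dots,H_l$ be the stabilisers of representatives of the orbits of remote vertices. All these groups are convex co-compact, by Theorem 2.3. By (iv), distinct vertices in one orbit are not adjacent. So (ii) implies that each family $\{P_1,\dots,P_r,H_j\}$ is malnormal. Let $Q=\Gamma/N$ be the quotient given by Theorem 7.1.

Collapse every edge of $T$ that does not lie over $E$, and take the quotient by $N$. Since $N$ is generated by elements with fixed points, the result is a tree $\overline T$. The group $Q$ acts on it with finite edge stabilisers. By (iii), $Q\backslash\overline T$ has one vertex and $r$ edges, and $F$ maps isomorphically to the fundamental group of this graph. So $F$ injects into $Q$, and there is a retraction $p\colon Q\to F$.

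Let $Q_0$ be a torsion-free, finite index normal subgroup of $Q$, and put $Q_1=(Q_0\cap\ker p)F$. This has finite index in $Q$. It is torsion-free, being an extension of one torsion-free group by another. So it acts on $\overline T$ with trivial edge stabilisers.

The petals of the rose give edges of $\overline T$ that join a vertex $v$ to $f_1v,\dots,f_rv$. These project to distinct loops in $Q_1\backslash\overline T$. We may therefore take $f_1,\dots,f_r$ among the stable letters of the Bass–Serre presentation of $Q_1$. As the edge groups are trivial, this gives
$$Q_1=F*Q_2,$$
where every vertex stabiliser in $Q_1$ is conjugate into $Q_2$.

Let $\Gamma_E$ be the inverse image of $Q_1$, and let $\rho_E$ be the composition $\Gamma_E\to Q_1\to Q_2\le Q$, in which the second map kills $F$. The $\Gamma_E$-stabiliser of a remote vertex injects into $Q_1$, and its image fixes a vertex of $\overline T$. So it injects into $Q_2$. $\square$

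Now let $E$ consist of the first edge of each petal, and let $E'$ consist of the third. Since the rose is embedded, no vertex of $\Gamma\backslash T$ meets both $E$ and $E'$. So the homomorphism $\rho=(\rho_E,\rho_{E'})$, defined on $\Gamma_E\cap\Gamma_{E'}$, kills $F$ and is injective on every vertex stabiliser.

The image of $\rho$ is virtually RFRS. Replace $\Gamma$ by the inverse image of a finite index RFRS subgroup, which still contains $F$. Replace $\Sigma$ by its inverse image in the corresponding cover. The hypotheses of Theorem 6.1 now hold, and $F\le\ker\rho\cap\ker\phi$. Hence $F$ lies in a virtual fibre, and Theorem 1.1 is proved. $\square$
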